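\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\eps{\varepsilon}
\newcommand\er{\mathfrak e}
\newcommand\Ys{\mathcal Y}
\newcommand\Zs{\mathcal Z}
\newcommand\Bs{\mathcal B}
\newcommand\Vm{\mathcal V}
\newcommand\Pol{\mathcal P}
\newcommand\re{\mathrm{Re}\,}
\newcommand\im{\mathrm{Im}\,}

\begin{document}

\title[Soliton resolution above the ground state]{Soliton resolution slightly above the ground state for the focusing energy-subcritical NLS, without spectral assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the linearization of the focusing nonlinear Schr\"odinger equation at its ground state has no embedded eigenvalue, in every dimension and for every energy-subcritical power. We then consider dimensions $N\ge5$ and any irrational, mass-supercritical and energy-subcritical power. We show that a radial solution whose mass-energy is at most slightly above that of the ground state blows up, scatters, or is asymptotic in $H^1$ to a ground state plus a free wave. Internal modes and threshold eigenvalues are allowed, and no Fermi golden rule is assumed.
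\end{abstract}

\maketitle

\section{Introduction}
We are concerned with the long time behavior of the solutions of
\begin{equation}\label{NLS}\tag{NLS}
iu_t+\Delta u+|u|^\alpha u=0,\qquad u(0)=\varphi\in H^1(\R^N),
\end{equation}
in the range
\begin{equation}\label{range}
N\alpha>4,\qquad (N-2)\alpha<4 .
\end{equation}
We refer to \cite{Caz} for the local theory and for the conservation of
\[
M(u)=\int|u|^2,\qquad E(u)=\frac12\int|\nabla u|^2-\frac1{\alpha+2}\int|u|^{\alpha+2}.
\]
Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^{\alpha+1}$ and set $Q_\omega=\omega^{1/\alpha}Q(\sqrt\omega\,\cdot)$. The ratio
\[
\mathcal{ME}(u)=\frac{E(u)M(u)^{\boldsymbol m}}{E(Q)M(Q)^{\boldsymbol m}},\qquad \boldsymbol m=\frac{4-(N-2)\alpha}{N\alpha-4},
\]
is scale invariant.

The region $\mathcal{ME}<1$ has two components. In the one containing $0$ all solutions scatter. This is due to Holmer, Roudenko and Duyckaerts \cite{HR2,DHR} for the 3D cubic equation, and to Fang, Xie and Cazenave \cite{FXC} in the whole range \eqref{range}; see also \cite{AN}. In the other component, radial solutions blow up if $N\ge3$ \cite{HR1}; see \cite{Yang,LiuYang} for recent results without symmetry. The level $\mathcal{ME}=1$ was classified in \cite{DR,CFR}.

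Above this level, ground states should appear as asymptotic states together with radiation. Nakanishi and Schlag \cite{NS} proved this for radial solutions of the 3D cubic equation with $\mathcal{ME}<1+\delta$. Their description of the solutions that stay near the ground state, like that of Schlag \cite{Schlag}, depends on the eigenvalue problem
\begin{equation}\label{eig}
L_+X=\nu Y,\qquad L_-Y=\nu X,
\end{equation}
where $L_+=-\Delta+1-(\alpha+1)Q^\alpha$ and $L_-=-\Delta+1-Q^\alpha$. Two obstacles arise for other powers and dimensions.

First, one must exclude embedded eigenvalues, $\nu>1$. This is usually an assumption. To our knowledge it has been proved only for $N=1$ \cite{KS,CGP} and for the 3D cubic equation \cite{LiYang}; see also the numerically assisted work \cite{MS}.

Second, there may be eigenvalues in $(0,1]$, called internal modes. They are absent for the 3D cubic equation \cite{CHS}, but computations find them for other powers \cite{CGNT}. General stability theorems that allow internal modes assume the nonvanishing of a Fermi golden rule coefficient \cite{SW,Cuc}. They also need a smooth nonlinearity, whereas $|u|^\alpha u$ is not $C^2$ when $N\ge6$.

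Our main result makes no assumption of either kind.

\begin{thm}\label{main}
Let $N\ge5$ and let $\alpha$ be an irrational number satisfying \eqref{range}. There exists $\delta>0$ such that, if $\varphi\in H^1(\R^N)$ is radial and $\mathcal{ME}(\varphi)<1+\delta$, then the solution $u$ of \eqref{NLS} satisfies one of the following.
\begin{enumerate}[\rm(i)]
\item It blows up in finite positive time.
\item There is $u^+\in H^1$ such that $\|u(t)-e^{it\Delta}u^+\|_{H^1}\to0$ as $t\to\infty$.
\item There are $u^+\in H^1$, $\omega>0$ and a real function $\theta$ such that
\[
\|u(t)-e^{i\theta(t)}Q_\omega-e^{it\Delta}u^+\|_{H^1}\to0\quad\text{as }t\to\infty .
\]
\end{enumerate}
\end{thm}

The first obstacle is removed in all dimensions and without symmetry. The mass-critical and mass-subcritical powers are included.

\begin{thm}\label{spec}
Let $N\ge1$, $\alpha>0$ and $(N-2)\alpha<4$. Let $X,Y\in H^2(\R^N)$ solve \eqref{eig} with $\nu>0$. Then $X=Y=0$ in each of the following cases:
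\begin{enumerate}[\rm(i)]
\item $\nu>1$;
\item $|X|+|Y|\le Ce^{-\kappa|x|}$ for some $\kappa>0$ with $\kappa^2>1-\nu$.
\end{enumerate}
\end{thm}

Part (ii) is also the key to the second obstacle. It says that an internal mode decays more slowly than $Q$. However small the mode is, it overtakes $Q$ far from the origin, and there the solution acquires zeros. The nonlinearity is singular at such a zero, and we show that this singularity must emit high frequency waves. Hence the mode cannot persist.

Theorem \ref{main} does not cover $N\le4$, nonradial data or large values of $\mathcal{ME}$. The irrationality of $\alpha$ is used only in Step 3 of Section \ref{sRig}, to ensure that certain powers $|t|^\mu$ are singular.

Several ideas come from earlier work. The reduction of asymptotic stability to a Liouville theorem is due to Martel and Merle \cite{MM}; here it rests on Tao's compact attractor \cite{Tao}. Komech and Komech \cite{KK} used the spreading of the time spectrum by the nonlinearity to prove rigidity for point interactions. Arguments that follow the signs of $X$ and $Y$ from infinity appear in \cite{CGP,LiYang}. The test functions that we use in the radial sector are those of Kwong \cite{Kwong}.

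Section \ref{sProof} reduces Theorem \ref{main} to a rigidity theorem and to an a priori bound, which is proved in Section \ref{sVir}. Theorem \ref{spec} is proved in Section \ref{sLin}. Section \ref{sComp} contains linear estimates, and Sections \ref{sDec}--\ref{sRig} prove the rigidity theorem. A lemma on integrals of powers of polynomials is left to the appendix.

\medskip
{\bf Notation:}\quad Except in Section \ref{sLin}, $N\ge5$, \eqref{range} holds and functions are radial. We set
\[
n=\tfrac{N-2}2,\quad \beta=\min\{\alpha,1\},\quad F(u)=|u|^\alpha u,\quad \varpi(r)=r^{-n}(1+r)^{-n}.
\]
Then $\varpi\in L^2(\R^N)$ and $1<n\alpha<2$, so that $\int_0^\infty s\,\varpi^\alpha ds<\infty$. We write $F'$ for the real-linear derivative of $F$, and $D=-i\partial_t$. The \emph{spectrum} of $h(t,r)$ is the support of its Fourier transform in $t$. We put
\[
h^*(r)=\sup_t|h(t,r)|,\qquad \|h\|_\Ys=\sup_r r^nh^*(r),\qquad \|g\|_\Zs=\int_0^\infty s^{n+1}g^*(s)\,ds .
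\]
The letters $c,C$ denote positive constants that may change from line to line.

\section{Sketch of the proof of Theorem \ref{main}}\label{sProof}
A \emph{compact solution} is a radial solution $v\in C(\R,H^1)$ whose range is relatively compact in $H^1$. Most of the paper is devoted to the following statement.

\begin{thm}\label{rigid}
Let $N,\alpha$ be as in Theorem \ref{main}. If $v$ is a compact solution, $M(v)=M(Q)$, and $\sup_t\inf_\theta\|v(t)-e^{i\theta}Q\|_{H^1}$ is sufficiently small, then $v=e^{i(t+\theta_0)}Q$.
\end{thm}

We deduce Theorem \ref{main} from it, from Proposition \ref{bound}, and from two known results.
\begin{enumerate}[(A)]
\item \cite[Theorem 1.12]{Tao} For every $A$ there is a compact set $\mathcal K\subset H^1$ of radial functions, invariant under the flow in both time directions, with the following property. If $u$ is a radial solution and $\sup_{t\ge0}\|u(t)\|_{H^1}\le A$, then $\mathrm{dist}_{H^1}(u(t)-e^{it\Delta}u^+,\mathcal K)\to0$ for some $u^+\in H^1$.
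\item \cite{FXC,HR1,CFR} A radial solution with $\mathcal{ME}\le1$ is of the form $e^{i(\omega t+\theta_0)}Q_\omega$, or else it scatters or blows up in at least one time direction.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{main}]
By scaling we assume $M(u)=M(Q)$. If $u$ is global and $\delta$ is small, Proposition \ref{bound} shows that (A) applies to a time translate of $u$, with $A$ independent of $u$. Every limit point of $u(t)-e^{it\Delta}u^+$ generates a compact solution $v$ with values in $\mathcal K$. Since $e^{it\Delta}u^+\to0$ weakly in $H^1$ and strongly in $L^{\alpha+2}$,
\[
M(v)=M(Q)-M(u^+),\qquad E(v)\le(1+\delta)E(Q).
\]
If this mass is zero, (ii) holds. Otherwise we claim that $v=e^{i(\omega t+\theta_0)}Q_\omega$, provided $\delta$ is small. The mass determines $\omega$, so the claim gives (iii).

If the claim fails, there are counterexamples $v_j\ne0$ with $\delta_j\to0$. Small solutions scatter, so $\mathcal K\setminus\{0\}$ is compact. Any limit point of any sequence $v_j(t_j)$ therefore generates a nonzero compact solution with $M\le M(Q)$ and $E\le E(Q)$. By (B), this limit point is $e^{i\theta}Q$. Thus $\sup_t\inf_\theta\|v_j(t)-e^{i\theta}Q\|_{H^1}\to0$. After rescaling by factors tending to $1$, we contradict Theorem \ref{rigid}.
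\end{proof}

\section{A virial bound}\label{sVir}
The next result is a simple form of the one-pass argument of \cite{NS}.

\begin{prop}\label{bound}
If $\eta>0$ is small, then every radial solution on $[0,\infty)$ with $M(u)=M(Q)$ and $E(u)\le E(Q)+\eta^2$ satisfies $\|\nabla u(t)\|_2^2\le2\|\nabla Q\|_2^2$ for all large $t$.
\end{prop}

\begin{proof}
Put $G=\|\nabla u\|_2^2$, $G_0=\|\nabla Q\|_2^2$ and $R=1/\eta$. Let $\phi\ge0$ be smooth, equal to $r^2$ for $r\le1$ and constant for large $r$, with $\phi''\le2$. Set $\phi_R=R^2\phi(\cdot/R)$ and $V=\int\phi_R|u|^2$. The localized virial estimate \cite{OT} is
\[
V''\le4N\alpha E(u)-(2N\alpha-8)G+CR^{-2}+CR^{-\alpha(N-1)/2}G^{\alpha/4}.
\]
We have $4N\alpha E(Q)=(2N\alpha-8)G_0$, $\alpha(N-1)>2$ and $\alpha<4$. Hence
\begin{equation}\label{conc}
V''\le-c(G-G_0)\quad\text{whenever } G\ge G_0+\eta .
\end{equation}
As $V\ge0$, there are arbitrarily large times at which $G<G_0+\eta$. If the conclusion fails, there is an interval $[t_1,t_2]$ on which $G\ge G_0+\eta$ and $G$ reaches $2G_0$, with $G(t_1)=G(t_2)=G_0+\eta$. By the subcritical local theory, $G$ needs a time at least $c$ to go from $3G_0/2$ to $2G_0$. Thus \eqref{conc} gives $V'(t_1)-V'(t_2)\ge c$, with $c$ independent of $\eta$.

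As in \cite{Banica}, we apply the sharp Gagliardo--Nirenberg inequality to $e^{is\phi_R}u(t_i)$. For all $s\in\R$ it gives
\[
G_0+\eta+sV'(t_i)+s^2\|u\nabla\phi_R\|_2^2\ge G_0\Bigl(\frac{\int|u|^{\alpha+2}}{\int Q^{\alpha+2}}\Bigr)^{\frac4{N\alpha}}\ge G_0+\eta-C\eta^2 .
\]
The last step uses the bound on $E(u)$ and $\int Q^{\alpha+2}=2(\alpha+2)G_0/(N\alpha)$. Hence $|V'(t_i)|\le C\eta\|u(t_i)\nabla\phi_R\|_2$. Along any sequence of counterexamples with $\eta\to0$, the $u(t_i)$ form a normalized radial optimizing sequence, so they are relatively compact in $L^2$. Therefore $\|u(t_i)\nabla\phi_R\|_2=o(R)$ and $V'(t_i)\to0$, a contradiction.
\end{proof}

\section{The linearized operator}\label{sLin}
Here $N\ge1$, $\alpha>0$ and $(N-2)\alpha<4$. We use the following classical facts \cite{Wei,Kwong,CGNT}. The function $Q$ is decreasing and comparable to $(1+r)^{-(N-1)/2}e^{-r}$. The operator $L_-$ is nonnegative, with kernel spanned by $Q$. The operator $L_+$ has exactly one negative eigenvalue, has no radial kernel, and is nonnegative on the orthogonal complement of the radial functions. Moreover
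\begin{equation}\label{LQ}
L_+Q=-\alpha Q^{\alpha+1},\qquad L_+(rQ')=2Q^{\alpha+1}-2Q .
\end{equation}

\begin{lem}\label{mono}
The function $\phi=-rQ'/Q$ is strictly increasing.
\end{lem}

\begin{proof}
This is well known. Let
\[
P=r^N\bigl(Q'^2-Q^2+\tfrac2{\alpha+2}Q^{\alpha+2}\bigr)+(N-2)r^{N-1}QQ'.
\]
Then $P'=r^{N-1}Q^2[(\frac{2N}{\alpha+2}-N+2)Q^\alpha-2]$, and the bracket is decreasing. Since $P(0)=P(\infty)=0$, we get $P>0$. Finally, $r^{N-1}Q^2\phi'=P+\frac\alpha{\alpha+2}r^NQ^{\alpha+2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spec}]
We may assume that $X,Y$ are real, not both zero, and belong to one spherical harmonic of degree $\ell$ (one parity if $N=1$). We identify them with their radial parts. Integrals are taken with respect to $r^{N-1}dr$.

\smallskip\noindent{\it Step 1: behavior at infinity.} The functions $U=X+Y$ and $V=X-Y$ satisfy
\begin{equation}\label{UV}
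\begin{pmatrix}(1+\nu-\Delta)V\\(1-\nu-\Delta)U\end{pmatrix}=\Vm\begin{pmatrix}V\\U\end{pmatrix},\qquad
\Vm=Q^\alpha\begin{pmatrix}1+\frac\alpha2&\frac\alpha2\\ \frac\alpha2&1+\frac\alpha2\end{pmatrix}.
\end{equation}
They are $O(e^{-\kappa r})$, where we put $\kappa=0$ in case (i). A nonzero solution of the free equation for $U$ is not square integrable at infinity in case (i), and is not $O(e^{-\kappa r})$ in case (ii). Variation of constants therefore gives
\[
U=O(e^{-(\kappa+\alpha/2)r}),\qquad V=c_1K+O(e^{-(\kappa+\alpha/2)r}),
\]
where $K>0$ is the decaying free solution for $V$. Iterating, we get $U=o(K)$ and $V=(c_1+o(1))K$. If $c_1=0$, the iteration gives decay faster than any exponential, so $U=V=0$. Thus $c_1\neq0$. After changing signs,
\begin{equation}\label{sys}
L_+X=-\nu Y,\quad L_-Y=-\nu X,\quad\text{and}\quad X,Y>0\text{ for large }r .
\end{equation}

\noindent{\it Step 2: $\ell\ge1$.} Let $r_0$ be the largest zero of $XY$, or $r_0=0$ if there is none. If $r_0=0$ or $X(r_0)=0$, the quadratic form of $L_+$ at $X1_{r>r_0}$ equals $-\nu\int_{r_0}^\infty XY<0$. If $Y(r_0)=0$, the same holds for $L_-$ and $Y1_{r>r_0}$. Both are impossible.

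\smallskip\noindent{\it Step 3: $\ell=0$, the sign of $X$.} Let $m(r)=\int_r^\infty QX$. By \eqref{sys},
\[
r^{N-1}Q^2(Y/Q)'=-\nu m ,
\]
so $m(0)=0$. Let $r_0\ge0$ be the largest zero of $m$. On $(r_0,\infty)$ the function $Y/Q$ decreases, hence $Y>0$ and $L_+X<0$ there. Since $m(r_0)=0$, the function $X$ has a last change of sign, at some $r_1>r_0$.

We claim that $X\le0$ on $(r_0,r_1)$. Suppose that $X(r)>0$ at a point of this interval. As $m(r_0)<m(r)$, $X$ is negative somewhere in $(r_0,r)$. So $r$ lies between two consecutive zeros of $X$ in $(r_0,r_1]$. The restrictions of $X$ to that interval and to $(r_1,\infty)$ span a plane on which $L_+$ is negative. This is impossible, and the claim follows.

If $r_0=0$ or $X(r_0)=0$, set $r_2=r_0$. Otherwise, redefine $X$ for $r<r_0$ as the solution of $L_+X=0$ with the same Cauchy data at $r_0$. Let $r_2$ be its first zero to the left of $r_0$, or $r_2=0$ if there is none. In all cases
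\begin{equation}\label{signs}
(r-r_1)X\ge0\ \text{ and }\ L_+X\le0\ \text{ on }(r_2,\infty),\qquad \int_{r_2}^\infty QX\le0 .
\end{equation}

\noindent{\it Step 4: conclusion.} Let $Z=(\phi-\phi(r_2))Q$. By Lemma \ref{mono} and \eqref{LQ}, $Z>0$ on $(r_2,\infty)$ and
\[
L_+Z=pQ,\qquad p=2-(2-\alpha\phi(r_2))Q^\alpha .
\]
Green's formula gives
\[
\int_{r_1}^\infty pQX=\int_{r_1}^\infty ZL_+X-r_1^{N-1}Z(r_1)X'(r_1)<0 .
\]
So $p$ is negative somewhere in $(r_1,\infty)$. It follows that $2-\alpha\phi(r_2)>0$, that $p$ is increasing, and that $p(r_1)<0$.

Green's formula on $(r_2,\infty)$ has no boundary term. Indeed, $X$ and $Z$ vanish at $r_2$ if $r_2>0$. If $r_2=0$, then $Z=O(r^2)$, $Z'=O(r)$ and $X'=O(r^{1-N})$. Since $(p-p(r_1))X\ge0$, we obtain
\[
p(r_1)\int_{r_2}^\infty QX\le\int_{r_2}^\infty pQX=\int_{r_2}^\infty ZL_+X<0 .
\]
Thus $\int_{r_2}^\infty QX>0$, which contradicts \eqref{signs}.
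\end{proof}

Let $\Sigma$ consist of $0$, $\pm1$ and the eigenvalues of \eqref{eig} in $(-1,1)$. This symmetric set is finite. Indeed, on the span of the functions $X$ associated with eigenvalues in $(0,1)$, we have $X\perp Q$ and $(L_+X,X)<(L_-^{-1}X,X)$ for $X\neq0$. On the other hand, $(L_+X,X)\ge\|X\|_2^2\ge(L_-^{-1}X,X)$ if $X$ is orthogonal to the finitely many eigenfunctions of $L_\pm$ with eigenvalue below $1$.

\section{Compact solutions}\label{sComp}
Let $G_\pm g(t)=i\int_{\pm\infty}^te^{i(t-t')\Delta}g(t')\,dt'$. On radial functions, the kernel of $e^{it\Delta}$ with respect to $s^{N-1}ds$ has modulus
\begin{equation}\label{ker}
C|t|^{-1}(rs)^{-n}\bigl|J_n\bigl(\tfrac{rs}{2|t|}\bigr)\bigr|\lesssim|t|^{-N/2}(1+rs/|t|)^{-n-1/2}.
\end{equation}
The time integral of the right-hand side is $C(rs)^{-n}$. Hence $G_\pm:\Zs\to\Ys$ is bounded. The functions $G_\pm g$ with $|g|\le\varpi^{1+\alpha}$ are locally equicontinuous on $\{r>0\}$, because the kernel is continuous in $L^1$ under changes of $t$ and $r$.

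For dyadic $S$, put $|g|_S=\sup_t\int_{S<|y|<2S}|g(t,y)|\,dy$. The integrals $G_\pm g$ converge absolutely if $\sum S^{-n}|g|_S<\infty$.

\begin{lem}\label{nonrad}
Let $(i\partial_t+\Delta)h=-g$, where $\sum S^{-n}|g|_S<\infty$ and $h$ has relatively compact range in $L^2$. Then $h=G_+g=G_-g$ and
\begin{multline}\label{rep}
h(t,r)=r^{-N}\int_0^{r/2}\!\!\int_\R\mu\Bigl(\frac{t-t'}{r^2},\frac sr\Bigr)g(t',s)\,dt'\,s^{N-1}ds\\+O\Bigl(r^{-n}\sum_{S\ge r/4}S^{-n}|g|_S\Bigr),
\end{multline}
where $\mu$ is a fixed function with $|\partial_t^i\partial_s^j\mu(t,s)|\lesssim(1+|t|)^{-2-i}$. In particular,
\begin{equation}\label{dec}
h^*(r)\lesssim\sum_S(r\max\{r,S\})^{-n}|g|_S\lesssim\varpi(r)\int_0^\infty\frac{s\,g^*(s)}{\varpi(s)}\,ds .
\end{equation}
\end{lem}

\begin{proof}
The first claim holds because $e^{-it\Delta}h(t)\rightharpoonup0$ as $t\to\pm\infty$. At time frequency $\sigma$, the kernel of $G_\pm$ is $\psi_\sigma(\max\{r,s\})\varphi_\sigma(\min\{r,s\})$, where
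\begin{equation}\label{bessel}
\varphi_\sigma(s)=(\sqrt\sigma s)^{-n}I_n(\sqrt\sigma s),\qquad\psi_\sigma(r)=(\sqrt\sigma/r)^nK_n(\sqrt\sigma r).
\end{equation}
For $\sigma<0$, the two operators correspond to the two square roots. The identity $G_+g=G_-g$ says that the distribution $\int\varphi_\sigma(s)\hat g(\sigma,s)s^{N-1}ds$ vanishes for $\sigma<0$.

Let $\chi_0$ be smooth, equal to $1$ on $[-1,\infty)$ and to $0$ on $(-\infty,-2]$. We may then subtract $(1-\chi_0(r^2\sigma))\psi_\sigma(r)\varphi_\sigma(s)$ from the kernel of $G_-$. To justify this, split the subtracted term into dyadic pieces $\sqrt{-\sigma}\sim k\gtrsim1/r$, and measure their time kernels in $L^1_tL^\infty_{s\sim S}$. If $kS\ge1$, the Bessel asymptotics and van der Corput's lemma bound the kernel by $(rS)^{-n-1/2}|t|^{-1/2}$, with rapid decay for $|t|\gg(r+S)/k$. Its norm is $O((rS)^{-n-1/2}((r+S)/k)^{1/2})$. If $kS\le1$, the same argument gives $O(r^{-n}k^n)$. These bounds sum to $O((rS)^{-n})$.

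Together with \eqref{ker}, this also bounds the contribution of $s\ge r/2$. For $s\le r/2$, what remains of the kernel is $r^{-2n}\hat\mu(r^2\sigma,s/r)$, where $\hat\mu(\sigma,s)=\chi_0(\sigma)\psi_\sigma(1)\varphi_\sigma(s)$. This function decays rapidly in $\sigma$. Its only singularity is of the type $\sigma^n$ or $\sigma^n\log\sigma$ at $0$, and $n\ge3/2$. The bounds on $\mu$ follow.
\end{proof}

\begin{lem}\label{decay}
A compact solution satisfies $v=G_\pm F(v)$ and $v^*\le C\varpi$, where $C$ depends only on $\sup_t\|v(t)\|_{H^1}$.
\end{lem}

\begin{proof}
The radial Sobolev inequality gives $v^*\lesssim r^{-n}$, hence $|F(v)|_S\lesssim S^{n+2-n\alpha}$. For $S\ge1$, H\"older's inequality and the mass bound give $|F(v)|_S\lesssim S^{2n-d}\sup_{s\sim S}v^*$, where $d=N\alpha/2-2>0$. So Lemma \ref{nonrad} applies. By \eqref{dec}, a bound $v^*\lesssim r^{-q}$ on $r\ge1$ with $q\ge n$ improves to the exponent $\min\{2n,q+d/2\}$. We iterate.
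\end{proof}

Let $\mathbf G$ act on pairs of functions: by $e^{-it}G_-e^{it}$ on the first component, and by the conjugate operator on the second. Its symbol is a boundary value of $\mathrm{diag}((1+\nu-\Delta)^{-1},(1-\nu-\Delta)^{-1})$. Let $T=\Vm\mathbf G$, and let $\Bs$ be the space with norm $\sup_r r^{n+1/2}e^{\alpha r/2}|q(r)|$. By \eqref{ker}, $T$ is the convolution in time with compact operators $T(t)$ on $\Bs$, and
\[
\|T(t)\|\lesssim\min\{|t|^{-1/2},|t|^{-N/2}\}.
\]
The next lemma is in the spirit of \cite{Bec}.

\begin{lem}\label{inv}
If $\chi\in C_c^\infty(\R)$ equals $1$ near $\Sigma$, then $(1-\chi(\nu))(1-\hat T(\nu))^{-1}$ is the identity plus the Fourier transform of a kernel $S(t)$ with $\int(1+|t|)^{1/4}\|S(t)\|\,dt<\infty$.
\end{lem}

\begin{proof}
Let $\nu\notin\Sigma$ and $q=\hat T(\nu)q$. Then $\hat{\mathbf G}(\nu)q$ solves \eqref{UV} in $\R^N$. It lies in $H^2$ if $|\nu|<1$. If $|\nu|>1$, one component is asymptotic to a single spherical wave. Since $\Vm$ is real and symmetric, Green's formula shows that the amplitude of this wave vanishes, so the solution again lies in $H^2$. Thus $q=0$, by the definition of $\Sigma$ and Theorem \ref{spec}. By Fredholm's alternative, $1-\hat T(\nu)$ is invertible.

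By \eqref{bessel}, $\hat T$ is smooth away from $\pm1$, and $\hat T,\hat T',\hat T''$ are $O(|\nu|^{-1/2})$ at infinity. Write
\[
(1-\hat T)^{-1}=1+\hat T+\hat T^2+\hat T^3(1-\hat T)^{-1}.
\]
The first three terms have kernels of the required type. After multiplication by $1-\chi$, the last term and its first two derivatives are integrable, so its kernel is $O((1+|t|)^{-2})$.
\end{proof}

\section{Frequency decomposition}\label{sDec}
From now on we suppose that Theorem \ref{rigid} fails. There is then a sequence of compact solutions $v$ of mass $M(Q)$, none of the form $e^{i(t+\theta_0)}Q$, whose distance to $\{e^{i\theta}Q\}$ tends to $0$ uniformly in time. We omit the index. Limits and $o(1)$ refer to this sequence, and constants are uniform along it. We freely extract subsequences and translate in time. Write
\[
v=b(t)Q+z,\qquad\int zQ\,dx=0,\qquad e^{i\theta}=b/|b|,\qquad \eps=\sup_r z^*/\varpi .
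\]
Then $0<\eps\lesssim1$ by Lemma \ref{decay}, and $1-|b|^2=\|z\|_2^2/\|Q\|_2^2$ is both $O(\eps^2)$ and $o(\eps)$. The equation gives
\begin{gather*}
ib'+b=\gamma,\qquad\gamma=-\|Q\|_2^{-2}\int(F(v)-Q^\alpha v)Q\,dx=O(\eps),\\
(i\partial_t+\Delta)z=-g,\qquad g=F(v)-bQ^{\alpha+1}+\gamma Q .
\end{gather*}
In particular,
\begin{equation}\label{gb}
g^*\lesssim\varpi^\alpha z^*+\eps Q,\qquad|e^{i\theta(t)}-e^{i\theta(t_0)+i(t-t_0)}|\lesssim(\eps|t-t_0|)^{1/4}.
\end{equation}
By \eqref{dec} and the formula for $\gamma$, we have $\eps\lesssim\int s\,\varpi^\alpha(z^*/\varpi)\,ds+o(\eps)$. Since $s\varpi^\alpha$ is integrable,
\begin{equation}\label{ann}
\eps\lesssim\sup_{1/C\le r\le C}z^*(r),
\end{equation}
and so $\eps\to0$. We put $L=\log(1/\eps)$.

Let $\langle\Sigma\rangle$ be the countable group generated by $\Sigma$. Fix $\kappa\in(0,1)$ such that $\kappa^2\notin\langle\Sigma\rangle$ and $\kappa^2>1-\nu$ for every positive $\nu\in\Sigma$. Set
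\[
W(r)=r^{n+1/2}e^{\kappa r}z^*(r).
\]

\begin{lem}\label{grow}
For every $A$ there is a fixed $r\ge1$ such that $\liminf W(r)/\eps\ge A$.
\end{lem}

\begin{proof}
We use \eqref{ann} and the equicontinuity of $z/\eps=G_-g/\eps$. After a time translation and a phase rotation, $b\to e^{it}$ and $z/\eps\to e^{it}w$ locally uniformly on $\{r>0\}$. Here $w\ne0$, $|w|\le\varpi$ and $\int wQ\,dx=0$. Also $\gamma/\eps\to e^{it}\gamma_0(t)$, where $\gamma_0$ is a real multiple of $\int Q^{\alpha+1}\re w\,dx$. Thus
\[
iw_t+\Delta w-w+Q^\alpha(w+\alpha\,\re w)+\gamma_0Q=0,
\]
and the corresponding integral equation holds. If $\Gamma$ is a real primitive of $\gamma_0$, then $w-i\Gamma Q$ solves the same equation without the last term.

Let $\chi\in C_c^\infty(\R\setminus\Sigma)$ be real and even, and let $h=\chi(D)(w-i\Gamma Q)$. Then $q=\Vm(h,\bar h)$ is bounded in $\Bs$ and satisfies $q=Tq$. By Lemma \ref{inv}, $h=0$. Since $w\perp Q$, it follows that $\chi(D)w=0$. A bounded function with finite spectrum is a trigonometric polynomial, so $w=\sum_{\nu\in\Sigma}e^{i\nu t}w_\nu$.

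We have $L_-\im w_0=0$ and $L_+\re w_0\in\R Q$. By \eqref{LQ}, $\re w_0$ is a multiple of $rQ'+\frac2\alpha Q$, which is not orthogonal to $Q$ because $N\alpha\ne4$. Hence $w_0=0$. Some pair $w_{\pm\nu}$ with $\nu>0$ is therefore nonzero. After adding multiples of $Q$, it yields a nonzero solution of \eqref{eig}. By Theorem \ref{spec}(ii), $e^{\kappa r}w^*(r)$ is unbounded at infinity. The lemma follows.
\end{proof}

Let $R\in(1,\infty]$ be the first radius $r\ge1$ at which $z^*=Q/4$. Then $R\to\infty$, and $W\lesssim e^{-(1-\kappa)r}$ for $1\le r\le R$. Let $\varrho$ be a point at which $W$ attains its maximum over this range, and put
\[
a=z^*(\varrho)\le Q(\varrho)/4 .
\]
Lemma \ref{grow} gives $W(\varrho)/\eps\to\infty$. Consequently
\begin{equation}\label{sizes}
\varrho\to\infty,\qquad\varrho\lesssim L,\qquad\eps^C\le a\le\eps,\qquad\eps Q(\varrho)=o(a).
\end{equation}
By maximality,
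\begin{equation}\label{inner}
\frac{z^*(r)}{Q(r)}\lesssim\frac a{Q(\varrho)}\,e^{-(1-\kappa)(\varrho-r)},\qquad1\le r\le\varrho .
\end{equation}

We now show that, up to an error much smaller than $a$, the spectrum of $v$ is concentrated near a finite set. Given $\chi\in C_c^\infty(\R)$, we write $h^\flat=\chi(D)h$ and $h^\sharp=h-h^\flat$. Constants may depend on $\chi$. Note that $|h^\flat|\lesssim h^*$.

\begin{prop}\label{tones}
Let $\er=L^{C_0}a^{1+\beta}Q(\varrho)^{\alpha-\beta}$ with $C_0$ large. There is a finite set $\Sigma_*\subset\langle\Sigma\rangle$ such that, whenever $\chi=1$ near $\Sigma_*$,
\begin{gather}
\|v^\sharp\|_\Ys\lesssim\er,\label{t1}\\
z^*(r)\lesssim\varrho^{N-1}a\,r^{-2n}+\er\,r^{-n}\quad\text{for }r\ge\varrho,\label{t2}\\
\|F(v)-F(v^\flat)-F'(e^{i\theta}Q)v^\sharp\|_\Zs\lesssim\eps^c\er .\label{t3}
\end{gather}
Moreover, there is a function $\Pol$ with spectrum in a fixed bounded set such that
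\begin{equation}\label{t4}
\|(F(v^\flat)-\Pol)1_{r<\varrho-x}\|_\Zs\lesssim(e^{-x}+\eps^c)\er\quad\text{for }x\ge0 .
\end{equation}
\end{prop}

\begin{proof}
For $\er\le\eta\le\eps$, let $H(\eta)$ be the following statement: there is a fixed finite set $\Sigma'\subset\langle\Sigma\rangle$ such that $\|v^\sharp\|_\Ys\lesssim\eta$ whenever $\chi=1$ near $\Sigma'$. Since $(D-1)b=O(\eps)$, $H(\eps)$ holds with $\Sigma'=\{1\}$. We show that $H(\eta)$ implies $H(\er+\eps^c\eta)$. As $\er\ge\eps^C$, a bounded number of iterations gives \eqref{t1}. The other conclusions are then Steps 2 and 3 below with $\eta=\er$.

Assume $H(\eta)$. Then $|b^\sharp|+\|z^\sharp\|_\Ys\lesssim\eta$, and
\begin{equation}\label{ode}
\Delta z^\flat=Dz^\flat-g^\flat,\qquad|Dz^\flat|\lesssim(z^\flat)^* .
\end{equation}

\noindent{\it Step 1: the origin.} Suppose that $z^*\lesssim\eps r^{-q}+\eta r^{-n}$ on $(0,1]$, which is true for $q=n$. By \eqref{gb} and \eqref{ode}, $|\Delta z^\flat|\lesssim r^{-n\alpha}(\eps r^{-q}+\eta r^{-n})$. Since $n\alpha<2$, two radial integrations replace $q$ by $\max\{q-c,0\}$. Hence
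\begin{equation}\label{orig}
z^*\lesssim\eps+\eta r^{-n}\quad\text{for }r\le1 .
\end{equation}

\noindent{\it Step 2: the exterior.} Let $\zeta$ be a smooth cutoff, equal to $0$ for $r\le\varrho-1$ and to $1$ for $r\ge\varrho$. By \eqref{sizes}, \eqref{inner} and \eqref{ode}, $z^\flat$ and $\partial_rz^\flat$ are $O(a)$ on $[\varrho-1,\varrho]$. Thus
\[
|(i\partial_t+\Delta)(\zeta z^\flat)|\lesssim a1_{[\varrho-1,\varrho]}+\zeta\eps Q+\zeta\varpi^\alpha\bigl((z^\flat)^*+\eta r^{-n}\bigr).
\]
We apply the first inequality in \eqref{dec}. Since $\varpi^\alpha\lesssim r^{-2-c}$ for $r\geq 1$, the source $\zeta\varpi^\alpha r^{-q}$ contributes $O(\varrho^{-c}r^{-q})$, for $q=n$ and for $q=2n$. So the term containing $z^\flat$ can be absorbed, and
\begin{equation}\label{ext}
z^*\lesssim\varrho^{N-1}a\,r^{-2n}+\eta r^{-n}\quad\text{for }r\ge\varrho .
\end{equation}

\noindent{\it Step 3: expansion of the nonlinearity.} Both $v$ and $v^\flat$ equal $e^{i\theta}Q+O(\eps\varpi)$. Hence
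\begin{equation}\label{lin}
|F(v)-F(v^\flat)-F'(e^{i\theta}Q)v^\sharp|\lesssim\eps^\beta\eta\,\varpi^\alpha r^{-n},
\end{equation}
and the right-hand side has $\Zs$ norm $O(\eps^\beta\eta)$.

Fix $J$ such that $J(1-\kappa)\ge2+\alpha$ and $\eps^{J/2}\le a^3$. Let $P_J$ be the Taylor polynomial of degree $J-1$ of $s^{\alpha/2}$ at $s=1$. Define $r_0$ by $\eta r_0^{-n}=\eps^{1/2}$. On $[r_0,\varrho]$ we put $\Pol=Q^\alpha P_J(|v^\flat|^2/Q^2)v^\flat$, so that
\[
|F(v^\flat)-\Pol|\lesssim Q^{1+\alpha}(\eps+z^*/Q)^J\lesssim a^3Q+L^Ca^{1+\alpha}e^{-(\varrho-r)}
\]
by \eqref{orig} and \eqref{inner}.

Outside $[r_0,\varrho]$, we let $\Pol$ be $F(b^\flat Q)+F'(b^\flat Q)z^\flat$, with the powers of $|b^\flat|^2$ replaced by their Taylor polynomials at $1$. There
\[
|F(v^\flat)-\Pol|\lesssim a^3\varpi^{1+\alpha}+(z^*)^{1+\beta}(Q+z^*)^{\alpha-\beta}.
\]
Where $z^*\lesssim\eta r^{-n}$, and in particular for $r\le r_0$, the last term is bounded by the right-hand side of \eqref{lin}. Elsewhere, \eqref{ext} bounds it by $L^Ca^{1+\beta}Q(\varrho)^{\alpha-\beta}\varpi^{1+\alpha}$. Taking $C_0$ large, we obtain
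\begin{equation}\label{sharp}
v^\sharp=G_-\bigl(F'(e^{i\theta}Q)v^\sharp\bigr)+(G_-\Pol-v^\flat)+O_\Ys(\er+\eps^\beta\eta).
\end{equation}

\noindent{\it Step 4: inversion.} Choose $\chi$ supported in the $d$-neighborhood of $\Sigma'$, where $d>0$ is arbitrary. The function $\Pol$ is a polynomial of bounded degree in $b^\flat$, $z^\flat$ and their conjugates, with coefficients depending on $r$. So the spectrum of $G_-\Pol-v^\flat$ lies in the $Cd$-neighborhood of a finite set $\Sigma''\subset\langle\Sigma\rangle$ independent of $d$. We take $\Sigma''$ symmetric about $1$ and containing $1+\Sigma$. Let $\chi_1$ be real, symmetric about $1$, equal to $1$ on the $2Cd$-neighborhood of $\Sigma''$, and supported in the $3Cd$-neighborhood.

Fix $t_0$. Set $h=e^{-i\theta(t_0)-i(t-t_0)}v^\sharp$ and $q=\Vm(h,\bar h)$. By \eqref{sharp} and \eqref{gb}, $(1-T)q$ is the sum of a term annihilated by $1-\chi_1(1+D)$ and a term whose $\Bs$ norm at time $t$ is $O(\er+\eps^c\eta(1+|t-t_0|)^{1/4})$. We apply Lemma \ref{inv} and evaluate at $t=t_0$. As $t_0$ is arbitrary,
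\[
\sup_t\|Q^\alpha(1-\chi_1(D))v^\sharp(t)\|_\Bs\lesssim\er+\eps^c\eta .
\]
Now $F'(e^{i\theta}Q)f=Q^\alpha((1+\frac\alpha2)f+\frac\alpha2e^{2i\theta}\bar f)$. On the right of \eqref{sharp}, we may therefore replace $v^\sharp$ by $\chi_1(D)v^\sharp$ and $e^{2i\theta}$ by $(b^\flat)^2$, at the cost of $O_\Ys(\er+\eps^c\eta)$. Up to this error, $v$ has its spectrum within $O(d)$ of a finite subset of $\langle\Sigma\rangle$ independent of $d$. This proves $H(\er+\eps^c\eta)$.
\end{proof}

\section{Existence of a zero}\label{sZero}
We fix $\chi$ as in Proposition \ref{tones}. On the Banach space of bounded functions of $t$ with spectrum in $\mathrm{supp}\,\chi$, the operator $D$ is bounded. Thus \eqref{ode} is an ordinary differential equation in $r$. So is the free equation $\Delta h=Dh$, and its solutions are holomorphic in $(t,r)$ for $\re r>0$.

\begin{lem}\label{profile}
We have $a\approx Q(\varrho)$, so that $\varrho\approx L$ and $\er\approx L^{C_0}a^{1+\alpha}$. After a time translation, $v^\flat(t,\varrho+x)/a$ converges locally uniformly to
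\begin{equation}\label{Uinf}
U_\infty(t,x)=c_0+c_0'x+\sum_{\sigma\in S}c_\sigma e^{i\sigma t-\sqrt\sigma x}.
\end{equation}
Here $S\subset(0,1]$ is finite, $1\in S$, $c_1\ne0$, and at least one other coefficient is nonzero.
\end{lem}

\begin{proof}
Translate so that $|z(0,\varrho)|\ge a/2$. Note that $\er=o(a)$, and that $g^*=o(z^*+a)$ at bounded distance from $\varrho$. By \eqref{ode} and Gronwall's lemma, $z^\flat(t,\varrho+x)/a$ converges to a nonzero solution $U_1$ of $iU_t+U_{xx}=0$ that is bounded in $t$. By \eqref{t1}, the limit does not depend on $\chi$, so its spectrum lies in $\Sigma_*$. It is therefore a combination of $1$, $x$ and the functions $e^{i\sigma t\pm\sqrt\sigma x}$ with $\sigma\in\Sigma_*$.

By the choice of $\varrho$, $|U_1|\le e^{-\kappa x}$ for $x\le0$. If $R-\varrho\to\infty$, this holds for all $x$, which is impossible since $\kappa^2\notin\Sigma_*$. So $R-\varrho$ is bounded, and $W(\varrho)\ge W(R)$ gives $a\approx Q(\varrho)$. Hence $v^\flat/a$ tends to $U_\infty=c_1e^{it-x}+U_1$ with $c_1\ne0$. Moreover $v^*\lesssim\eps^c\varpi$ for $r\ge\varrho-1$, so that \eqref{t2} gives
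\begin{equation}\label{tail}
\|(v^*)^{1+\alpha}1_{r>s}\|_\Zs\lesssim(s^{-c}+\eps^c)\er\quad\text{for }s\ge\varrho-1 .
\end{equation}

Let $\sigma\in\Sigma_*\setminus\{0\}$, and let $\chi_\sigma$ be a cutoff to a small neighborhood of $\sigma$. By \eqref{tail}, $\chi_\sigma(D)v$ differs by $O_\Ys(\er)$ from $h_\pm=\chi_\sigma(D)G_\pm(F(v)1_{r<\varrho})$. For $x\ge0$, $h_\pm(\cdot,\varrho+x)$ is obtained from $h_\pm(\cdot,\varrho)$ by the multiplier $\psi_D(\varrho+x)/\psi_D(\varrho)$. Near $\sigma$, this multiplier converges smoothly to $e^{-\sqrt Dx}$. So the coefficient of $e^{i\sigma t}$ in $U_\infty$ is a multiple of $e^{-\sqrt\sigma x}$. For $\sigma<0$ this holds with both square roots, and the coefficient vanishes. Finally, the bound on $U_1$ for $x\le0$ shows that $U_1$ contains only frequencies $\sigma<\kappa^2$.
\end{proof}

Let $U(t,r)$ be the solution of $\Delta U=DU$ with the same Cauchy data as $v^\flat/a$ at $r=\varrho$. At bounded distance from $\varrho$ we have $v^\flat/a=U+O(a^\alpha)$. Also, $U(t,\varrho+x)\to U_\infty$ locally uniformly in $\C^2$.

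\begin{prop}\label{zero}
After a further time translation, there is $r_*=\varrho+O(1)$ such that, in a fixed neighborhood of $0\in\C^2$,
\[
U(t,r_*+x)=\bigl(x-\xi_1(t)-i\xi_2(t)\bigr)B(t,x).
\]
The functions $\xi_1,\xi_2,B$ are holomorphic and converge along the sequence. The $\xi_i$ are real for real $t$ and vanish at $0$. Moreover $|B|\ge c$, and the limit of $\xi_2$ is not identically zero.
\end{prop}

\begin{proof}
Let $\mathcal H$ be the closure of the set of time translates of $U_\infty$. It is compact, and its elements differ from \eqref{Uinf} only by the phases of the $c_\sigma$. By a diagonal argument, each of them is the limit of suitable time translates of our sequence.

Let $\Omega$ be the set of $x\in\R$ for which some element of $\mathcal H$ vanishes at a point $(t,x)$ with $\im t>0$. It is open by Hurwitz's theorem. It is bounded above, because the lowest frequency dominates on $\{\im t\ge0\}$ for large $x$. For very negative $x$, the highest frequency dominates on $\{\im t\le0\}$. Since an exponential sum with at least two terms has zeros, $\Omega$ is not empty. Let $x_0=\sup\Omega$, so that $x_0\notin\Omega$.

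The coefficient of the lowest frequency does not vanish at $x_0$. Otherwise Rouch\'e's theorem would give zeros with large $\im t$ for $x$ slightly larger than $x_0$. Hence zeros with $\im t>0$ and $x\to x_0$ have bounded imaginary parts. After translation, they converge to a zero of some $U_0\in\mathcal H$. This zero is real, and we place it at $(0,x_0)$.

\smallskip\noindent{\it Step 1.} At a real zero $(t_1,x_1)$ of an element of $\mathcal H$ with $x_1\ge x_0$, the $x$-derivative does not vanish. Otherwise, parabolic rescalings at this point would converge to a nonzero multiple of $e^{it\partial_x^2}x^j$ with $j\ge2$. For $t=is$ with $s>0$, this is a Hermite polynomial, which has a positive root. Hurwitz's theorem would then give a point of $\Omega$ larger than $x_1$.

Near such a point the zero set is therefore a graph $x=\xi(t)$, and $\xi$ is not constant. Call the zero \emph{persistent} if $\xi(t)$ is real for real $t$.

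\smallskip\noindent{\it Step 2.} There is no persistent zero with $x_1>x_0$. Otherwise, by compactness and Step 1, we could choose one with $x_1$ maximal. Then $\xi$ has a local maximum at $t_1$ on the real line. For $x$ slightly larger than $x_1$, the solutions of $\xi(t)=x$ near $t_1$ are not real and come in conjugate pairs. This gives $x\in\Omega$, which is false.

\smallskip\noindent{\it Step 3.} Choose a small disc $\mathcal D$ centered at $t=0$, and then a small interval $I$ centered at $x_0$, so that $U_0\ne0$ on $\partial\mathcal D\times\bar I$. Take $U'\in\mathcal H$ close to $U_0$ with a zero $(t,x_-)\in\mathcal D\times I$, $\im t>0$. Let $x=\xi(t)$ describe the zero set of $U'$. For $x\in I$ with $x>x_0$, the function $U'(\cdot,x)$ has zeros in $\mathcal D$, none of them with $\im t>0$. If $\xi$ were real on the real axis, these zeros would be real and persistent. Hence $\im\xi\not\equiv0$ on the real axis, and we can pick $x_+\in I$ such that $U'(\cdot,x_+)$ has no zero in the closed upper half of $\mathcal D$.

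Translate the sequence so that $U(t,\varrho+x)\to U'$. Eventually, $U(\cdot,\varrho+x)$ has a zero in the open upper half of $\mathcal D$ for $x=x_-$, none in the closed upper half for $x=x_+$, and none on $\partial\mathcal D$ in between. So it has a real zero for some intermediate $x$. We move this zero to $t=0$ and apply the implicit function theorem.
\end{proof}

\section{Rigidity}\label{sRig}
We test the equation against a high frequency pulse passing through the zero $(0,r_*)$. The total must be negligible, because $v$ does not radiate. We show that this zero gives a contribution which the rest of space-time cannot cancel.

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $p_0\ge1$ be the order of vanishing at $0$ of the limit of $\xi_2$. Fix $\delta>0$ with $16\delta(p_0(\alpha+2)+1)\le1$. Near $0$, the function $\xi_2$ is the product of a factor bounded away from zero and of $\prod_{i=1}^{p_0}(t-t_i)$, with $t_1=0$. Among the numbers $\varrho^{4^m/\delta}$, $0\le m\le p_0$, choose $k$ such that no $|t_i|$ lies in $[k^{-3},k^{-1}]$. Set $t_*=k^{-2+4\delta}$. Then
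\begin{equation}\label{monomial}
\xi_2(t)=y_*\bigl(t^l+O(k^{-1/2}t_*^l)\bigr)\quad\text{for }|t|\le t_*,
\end{equation}
where $1\le l\le p_0$, $y_*$ is real and $|y_*|\gtrsim k^{-p_0}$.

We call a quantity \emph{negligible} if it can be made $O(k^{-A})$ for any prescribed $A$. We have $\varrho\le k^\delta$. Since $k$ is a bounded power of $\varrho\approx L$, both $\eps^c$ and $e^{-c\varrho}$ are negligible. We write $\langle f,h\rangle=\re\iint f\bar h\,r^{N-1}dr\,dt$.

\smallskip\noindent{\it Step 1: the test wave.} For $\lambda\approx k$, consider the system
\begin{equation}\label{stat}
\begin{pmatrix}(\Delta+\lambda^2)\Psi_1\\(\Delta-\lambda^2-2)\Psi_2\end{pmatrix}+\Vm\begin{pmatrix}\Psi_1\\ \Psi_2\end{pmatrix}=0 .
\end{equation}
We first solve it approximately in $\R^N$ in the form $\Psi_j=e^{i\lambda x_1}\sum_m\lambda^{-m}a_{j,m}(x)$, with $a_{1,0}=1$ and $a_{2,0}=a_{2,1}=0$. The $a_{1,m}$ are found by integration from $x_1=-\infty$, and the $a_{2,m}$ algebraically. They are $O((1+|x|)^m)$, together with their derivatives. The $a_{2,m}$ decay exponentially, and so do the $a_{1,m}$ with $m\geq1$ on $\{x_1\le0\}$. A long finite sum solves \eqref{stat} on $\{|x|\le\varrho\}$ with negligible error. We take its spherical mean.

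Write the spherical mean of $e^{i\lambda x_1}$ as $H_-(\lambda r)+H_+(\lambda r)$, where $H_\pm(s)\sim c_\pm s^{-n-1/2}e^{\pm is}$ are its Hankel parts. On $[\varrho/4,\varrho/2]$, $\Psi_2$ is negligible and $\Psi_1$ solves the free equation with negligible error. By stationary phase on the sphere, the incoming part of $\Psi_1$ is that of the free wave, and its outgoing part is $e^{i\lambda r}$ times a symbol in $\lambda$. After a negligible modification, we may thus extend $\Psi_1$ and $\Psi_2$ by
\[
\Psi_1=H_-(\lambda r)+S(\lambda)H_+(\lambda r),\qquad\Psi_2=0\qquad(r\ge\varrho/2),
\]
where $|\partial_\lambda^jS|\lesssim k^{-j}$.

Let $0\le\vartheta\in C_c^\infty(\R)$ be nonzero. For $\lambda_0\in[k,2k]$, to be chosen in Step 4, let $dm=\vartheta((\lambda-\lambda_0)k^{3\delta-1})\,d\lambda$ and
\[
\Psi=\int e^{i\lambda r_*-i\lambda^2t}\Psi_1\,dm+e^{2i(\theta(0)+t)}\,\overline{\int e^{i\lambda r_*-i\lambda^2t}\Psi_2\,dm}.
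\]
Then $f=(i\partial_t+\Delta)\Psi$ is supported in $r\le\varrho/2$ and decays rapidly in $t$. It equals $-F'(e^{i(\theta(0)+t)}Q)\Psi$ up to a negligible error. Also $\int|\Psi|\,dt\lesssim k^Cr^{-n}$, so that $|\langle h,\Psi\rangle|\lesssim k^C\|h\|_\Zs$.

For $r\ge\varrho/2$, write $\Psi=\Psi_-+\Psi_+$ according to $H_\pm$, and put $d_\pm=r\pm r_*$. By integration by parts in $\lambda$, $\Psi_\pm$ is negligible and rapidly decaying outside the set
\begin{equation}\label{ray}
\Bigl|t\mp\frac{d_\pm}{2\lambda_0}\Bigr|\le Ck^{-1-3\delta}|d_\pm|+t_* .
\end{equation}

\noindent{\it Step 2: the total is negligible.} We have $\Psi=\Psi_0-G_-f$, where $\Psi_0$ is a free wave. Since $v=G_\pm F(v)$, we get $\langle F(v),\Psi_0\rangle=0$ and $\langle F(v),\Psi\rangle=-\langle v,f\rangle$. The spectra of $\Psi$ and $f$ lie in $\{|\sigma|\gtrsim k^2\}$, so $\langle v,f\rangle=\langle v^\sharp,f\rangle$. As $F'$ is symmetric, \eqref{gb}, \eqref{t1} and \eqref{t3} show that $\langle F(v^\flat/a),\Psi\rangle$ is negligible.

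The function $\Pol$ is orthogonal to $\Psi$ at each radius. Hence \eqref{t4} and \eqref{tail} show that, for every $A$, there is $\Lambda$ such that
\begin{equation}\label{total}
\langle F(v^\flat/a)1_{\mathcal R},\Psi_-+\Psi_+\rangle=O(k^{-A}),\qquad\mathcal R=[\varrho-\Lambda\log k,\ k^\Lambda].
\end{equation}

\noindent{\it Step 3: the contribution of the zero.} Fix a small $x_*>0$. We claim that, uniformly in $\lambda_0$,
\begin{equation}\label{signal}
\Bigl|\iint_{|r-r_*|<x_*}F(U)\overline{\Psi_-}\,r^{N-1}dr\,dt\Bigr|\ge k^{-A_0},
\end{equation}
where $A_0$ depends only on $N$, $\alpha$ and $p_0$. By \eqref{ray}, we may insert a smooth cutoff to $|t|\le1/k$. The integral is then a nonzero constant times
\[
\iint(r_*/\lambda)^{n+1/2}e^{i\lambda^2t}I(t,\lambda)\,dm\,dt,\quad I=\int_{-x_*}^{x_*}F(U(t,r_*+x))\,e^{i\lambda x}h(\lambda,x)\,dx .
\]
Here $h$ is holomorphic in $x$ and a symbol in $\lambda$, and $h(\lambda,0)=1+O(1/k)$.

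With $y=x-\xi_1(t)$, we have $F(U)=(y^2+\xi_2^2)^{\alpha/2}(y-i\xi_2)F(B)$, and $F(B)$ extends holomorphically. Let $s=C_1/k$, with $C_1$ so large that $|\xi_2|\le s/2$ for complex $|t|\le2/k$. The part of $I$ where $|y|>s$ is holomorphic and bounded in this disc. For $|y|<s$, we expand the holomorphic factors in powers of $y$. Odd powers integrate to zero. For real $|\xi_2|<s$,
\[
\int_{-s}^s(y^2+\xi_2^2)^{\frac\alpha2}y^{2m}dy=B_m|\xi_2|^{\alpha+1+2m}+\sum_{j\ge0}\binom{\alpha/2}j\frac{2s^{\alpha+1+2m-2j}\,\xi_2^{2j}}{\alpha+1+2m-2j},
\]
where $B_m=\Gamma(m+\frac12)\Gamma(-m-\frac{\alpha+1}2)/\Gamma(-\frac\alpha2)$. Since $\alpha$ is not an integer, these numbers are finite and nonzero, and they grow polynomially in $m$. Therefore
\[
I=I_0+|\xi_2|^{\alpha+1}\xi_2\,I_1,\qquad I_1=-iB_0F(B(0,0))+O(k|t|+1/k).
\]
Here $I_0$ is holomorphic and bounded for $|t|\le2/k$, and $|\partial_\lambda^jI_1|\lesssim k^{-j}$.

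Integration by parts in $t$ shows that the contribution of $I_0$ is negligible. Integration by parts in $\lambda$ restricts the other term to $|t|\le t_*$, where \eqref{monomial} applies. Put $\mu=l(\alpha+2)$. As $\alpha$ is irrational, $\mu$ is not an integer. So the Fourier transform of $|t|^\mu(\mathrm{sgn}\,t)^l$ at $\lambda^2$ is $c_\mu\lambda^{-2\mu-2}$ with $c_\mu\ne0$. Up to a negligible error and a factor bounded below, our integral is thus
\[
|y_*|^{\alpha+2}\int(r_*/\lambda)^{n+1/2}\bigl(c_\mu\lambda^{-2\mu-2}+O(k^{-1/2}t_*^{\mu+1})\bigr)\,dm .
\]
By the choice of $\delta$, the first term dominates. This proves \eqref{signal}. Multiplying $dm$ by a constant of modulus one, which affects no other step, we may assume that the integral in \eqref{signal} is real. We now fix $A>A_0$ and the corresponding $\Lambda$.

\smallskip\noindent{\it Step 4: the other contributions.} It remains to choose $\lambda_0$ so that two terms in \eqref{total} are $O(k^{-A})$. They are the contribution of $\Psi_+$ on $\mathcal R$, and that of $\Psi_-$ on $\mathcal R\cap\{|r-r_*|>x_*\}$. Divide these sets into intervals $[r_0,r_0+\ell]$ with $\ell\approx k^{-\delta}r_0/\varrho$. On each of them, put $r=r_0+\ell y$ and $t=\ell^2\tau$. The set \eqref{ray} lies in $|\tau|\ll k^{-1/2}$.

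Let $A'$ be large in terms of $A$ and $\Lambda$. We claim that for $|\tau|\le1$ and $0\le y\le1$,
\begin{equation}\label{poly}
v^\flat/a=\Pi(\tau,y)+O(k^{-A'}),
\end{equation}
where $\Pi$ is a polynomial of degree at most $p$, and $p\ge1/\delta$ does not depend on the interval or on $k$.

If $r_0\le2\varrho$, then $v^*\lesssim ak^C$ near $r_0$. So $v^\flat/a$ differs negligibly from the free solution with the same Cauchy data at $r_0$, whose derivatives are all $O(k^C)$. If $r_0>2\varrho$, we apply \eqref{rep} to $\zeta v^\flat$, with $\zeta$ as in Section \ref{sDec}. The source is the sum of a term $O(a)$ supported in $[\varrho-1,\varrho]$ and of a term that is $O(\er)$ in $\Zs$, by \eqref{tail}. So $v^\flat/a$ differs negligibly from a function whose derivatives $\partial_t^i\partial_r^j$ are $O(\varrho^Cr^{-2n-2i-j})$. In both cases, Taylor's formula gives \eqref{poly}.

The function $v^\flat/a$ solves the free equation with negligible error. Hence the polynomial
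\[
\frac r{r_0}\Bigl(i\partial_\tau+\partial_y^2+\frac{(N-1)\ell}r\partial_y\Bigr)\Pi
\]
is $O(k^{-A'})$ as a distribution, and therefore in every norm. It follows that $\|\partial_\tau\Pi(\tau,\cdot)\|\lesssim\|\Pi(\tau,\cdot)\|+k^{-A'}$, where the norm is the largest modulus of a coefficient. If $\|\Pi(0,\cdot)\|\le k^{-A'}$, then $\Pi=O(k^{-A'})$ and we discard the interval. Otherwise we divide $\Pi$ by $\|\Pi(0,\cdot)\|$, which is at most $k^C$. By Gronwall's lemma, the resulting polynomial has bounded coefficients.

At distance at least $k^{-1/(4p)}$ from the roots of $\Pi(0,\cdot)$, we have $|\Pi(0,y)|\gtrsim k^{-1/4}$. There $F(\Pi)$ is holomorphic and bounded for $|\tau|\le k^{-1/2}$. In the variable $\tau$, the pulse has frequency of order $K^2$, where $K=Ck\ell\ge k^{1-\delta}$. So this part is negligible, by integration by parts in $\tau$.

There remain at most $p$ intervals $I'$ in the variable $y$, of length $O(k^{-1/(4p)})$. Put $d=k^{-1/(4p)}/K$. By \eqref{ray}, the pulse $\Psi_\pm$ crosses $I'$ during a $\tau$-interval of length $O(d)$. We apply Lemma \ref{tame} to $I'$ with $\tau_0=k^{-1/2}$. Suppose that the crossing interval is at distance at least $2d$ from the exceptional times of that lemma. Then, for each $\lambda$, the integral in $y$ is holomorphic and $O(k^C)$ on discs of radius $cK^{-2}k^{1/(4p)}$ centered near the crossing interval. We insert a time cutoff at scale $d$ and integrate by parts in $\tau$. Each integration gains $k^{-1/(4p)}$, so the contribution is negligible.

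The crossing takes place near $t=\pm d_\pm/(2\lambda_0)$. Each exceptional time therefore rules out a fraction $O(\ell k^{-1/(4p)}/|d_\pm|)$ of the values $\lambda_0\in[k,2k]$. Summing over all intervals and both signs, the excluded fraction is $O(k^{-1/(4p)}\log k)=o(1)$. We choose $\lambda_0$ outside the excluded set. Then \eqref{total} and \eqref{signal} give $k^{-A_0}\lesssim k^{-A}$, which is false since $k\to\infty$.
\end{proof}

\section{Appendix: integrals of powers of polynomials}

\begin{lem}\label{tame}
Let $\Pi(\tau,y)$ be a polynomial of degree at most $p$ with coefficients bounded by $A$. Assume that some coefficient of $\Pi(0,\cdot)$ has modulus $1$. Let $I\subset[0,1]$ be an interval, $K\ge1$ and $0<d\le\tau_0\le1$. There is a set of at most $C$ exceptional real numbers, depending only on $\Pi$ and $I$, with the following property. If $\tau_1\in[-\tau_0,\tau_0]$ is at distance at least $d$ from this set, and if $h$ is holomorphic for $|y|<2$ with $|h|\le e^{K|\im y|}$, then
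\[
\tau\mapsto\int_IF(\Pi(\tau,y))\,h(y)\,dy
\]
extends holomorphically, with modulus at most $C$, to the disc $|\tau-\tau_1|<cd/(1+K\tau_0^{1/p})$. The constants depend only on $p$, $A$ and $\alpha$.
\end{lem}

\begin{proof}
Let $\tilde\Pi$ be the polynomial with conjugate coefficients, so that $F(\Pi)=(\Pi\tilde\Pi)^{\alpha/2}\Pi$ at real points. Let $y_\pm$ be the endpoints of $I$, and regard $\Pi\tilde\Pi\,(y-y_-)(y-y_+)$ as a polynomial in $y$. The exceptional numbers are the real parts of the zeros of its leading coefficient and of the discriminant of its square-free part.

For $|\tau-\tau_1|<d$, its distinct roots $y_i(\tau)$ are holomorphic. The differences $y_i-y_j$ and the leading coefficient do not vanish there. Each of these functions is constant or takes every value a bounded number of times. By Bloch's theorem applied to their logarithms, their logarithmic derivatives are $O(1/d)$ on the disc of radius $d/2$. Given a small $\gamma>0$, their relative variation is thus at most $\gamma$ on a disc of radius $cd$.

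Consider the roots with $|y_i(\tau_1)|\le3$. Since $y_-$ is constant, they stay bounded on this disc. Apart from $y_\pm$, they satisfy $|\Pi(0,y_i)|\lesssim\tau_0$ or $|\tilde\Pi(0,y_i)|\lesssim\tau_0$. So they stay within $O(\tau_0^{1/p})$ of a fixed set of at most $2p$ points, and by connectedness they move by $O(\tau_0^{1/p})$. By the Schwarz lemma, they move by at most $\gamma/K$ on the disc in the statement.

The map $y_i(\tau_1)\mapsto y_i(\tau)-y_i(\tau_1)$, defined on these roots, is $\gamma$-Lipschitz. Apply Whitney's linear extension operator to it. We obtain a function $\Phi_\tau$ on $\C$ that is holomorphic in $\tau$, with Lipschitz constant $O(\gamma)$ and modulus $O(\gamma/K)$. After averaging with $\overline{\Phi_{\bar\tau}(\bar y)}$, it is real when $\tau$ and $y$ are real. It vanishes at $y_\pm$.

For $y\in I$ and for every root, the number $y+\Phi_\tau(y)-y_i(\tau)$ differs from $y-y_i(\tau_1)$ by a relative error $O(\gamma)$. Hence $(\Pi\tilde\Pi)(\tau,y+\Phi_\tau(y))$ has positive real part, except for finitely many $y$ that do not depend on $\tau$. The integral
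\[
\int_I\bigl[(\Pi\tilde\Pi)^{\alpha/2}\Pi\,h\bigr]\bigl(\tau,y+\Phi_\tau(y)\bigr)\,\bigl(1+\partial_y\Phi_\tau(y)\bigr)\,dy
\]
is therefore holomorphic in $\tau$ and bounded. For real $\tau$, a change of variable shows that it equals the integral in the statement.
\end{proof}

\end{document}
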